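\documentclass[11pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newcommand\FF{{\mathbb F}}
\newcommand\NN{{\mathbb N}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\cM{{\mathcal M}}
\newcommand\cV{{\mathcal V}}
\newcommand\cP{{\mathcal P}}
\newcommand\cU{{\mathcal U}}
\newcommand\pfrak{{\mathfrak p}}
\newcommand\vf{{\boldsymbol f}}
\newcommand\vg{{\boldsymbol g}}
\newcommand\pitilde{\tilde{\pi}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\ls}[1]{(\!(#1)\!)}
\newcommand{\hde}[1]{\partial^{(#1)}}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

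\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Mahler functions in independent bases]{Algebraic independence of Mahler functions and their values in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the algebraic independence conjecture of Loxton and van der Poorten over fields of positive characteristic: Mahler functions in pairwise multiplicatively independent bases generate linearly disjoint fields. Over a global function field, we prove the same for their values at arbitrary algebraic points. The bases may be divisible by the characteristic $p$. As a consequence, the periods of $t$-motives are independent of the Mahler values in bases which are not powers of $p$. The main new ingredient is a non-vanishing theorem along Mahler orbits, which takes over the role played by the subspace theorem in characteristic zero.
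\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be a field and $k\geq 2$ an integer. A Laurent series $f\in F\ls{z}$ is a \emph{$k$-Mahler function} if
\begin{equation}\label{eq:mahler}
 p_0(z)f(z)+p_1(z)f(z^k)+\ldots+p_r(z)f(z^{k^r})=0
\end{equation}
for some polynomials $p_0,\ldots,p_r\in F[z]$ which are not all zero. The standard example is $\sum_{n\geq 0}z^{k^n}$. More generally, the generating series of every $k$-automatic sequence is a $k$-Mahler function.

Loxton and van der Poorten conjectured that, over the algebraic numbers, irrational Mahler functions in multiplicatively independent bases are algebraically independent (see \cite{vdP}). Adamczewski and Bell \cite{AB} showed that in characteristic zero an irrational series cannot be a Mahler function in two such bases, and Sch\"afke and Singer \cite{SS} gave a second proof. The conjecture itself was proved by Adamczewski, Dreyfus, Hardouin and Wibmer for two bases, and by Adamczewski and Faverjon for any number of bases.

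\begin{thm}[see \cite{ADHW}, \cite{AF}]\label{thm:char-zero}
Let $k_1,\ldots,k_m\geq 2$ be pairwise multiplicatively independent, and let $f_j\in\overline{\QQ}\ps{z}$ be a $k_j$-Mahler function which is not rational. Then $f_1,\ldots,f_m$ are algebraically independent over $\overline{\QQ}(z)$.
\end{thm}

In \cite{AF}, this is derived from a corresponding theorem on the values $f_j(\alpha_j)$ at algebraic points. For linear disjointness results in that setting, see \cite{AF26}.

Mahler functions also matter in characteristic $p>0$. Over a finite field, every algebraic Laurent series is a $p$-Mahler function, and Denis observed that the Carlitz period $\pitilde$ and certain Carlitz logarithms are values of $p$-Mahler functions (cf.~\cite{De}). For a single base, Fernandes \cite{Fe1}, \cite{Fe2} proved the analog of Nishioka's theorem and studied the lifting of algebraic relations. As far as we know, the analog of Theorem~\ref{thm:char-zero} has remained open.

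The existing proofs do not apply. The one in \cite{ADHW} uses the complex analytic results of \cite{SS} and difference Galois theory in characteristic zero. The one in \cite{AF} uses a non-vanishing theorem derived from the work of Corvaja and Zannier \cite{CZ}, and so from the subspace theorem. The non-vanishing theorem is false in characteristic $p$. For example, $\theta^{-1}$ and $(\theta+1)^{-1}$ are multiplicatively independent in $\FF_p(\theta)$, but
\begin{equation}\label{eq:counterexample}
 X_1-X_2-X_1X_2\quad\text{vanishes at}\quad \bigl(\theta^{-p^a},(\theta+1)^{-p^a}\bigr)\quad\text{for all }a\geq 0.
\end{equation}

\medskip

Our first result settles the problem in every characteristic. Let $\cM_k\subseteq F\ls{z}$ be the field generated by all $k$-Mahler functions.

\begin{thm}[see Thm.~\ref{thm:functions} and Cor.~\ref{cor:functions}]
Let $F$ be any field, and let $k_1,\ldots,k_m\geq 2$ be pairwise multiplicatively independent. Then $\cM_{k_1},\ldots,\cM_{k_m}$ are linearly disjoint over $F(z)$.

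In particular, if no $k_j$ is a power of the characteristic, and $f_j$ is a $k_j$-Mahler function which is not rational, then $f_1,\ldots,f_m$ are algebraically independent over $F(z)$.
\end{thm}

For the second result, let $K=\FF_q(\theta)$, let $v$ be any place of $K$, and let $\CC_v\supseteq\bar K$ be the completion of an algebraic closure of $K_v$. Let $\cV_k\subseteq\CC_v$ be the field generated by all values $f(\alpha)$, where $f$ is a $k$-Mahler function with coefficients in $\bar K$, and $\alpha\in\bar K$ with $0<|\alpha|_v<1$ is not a pole of $f$.

\begin{thm}[see Thm.~\ref{thm:values} and Cor.~\ref{cor:periods}]
Let $k_1,\ldots,k_m\geq 2$ be pairwise multiplicatively independent. Then $\cV_{k_1},\ldots,\cV_{k_m}$ are linearly disjoint over $\bar K$.

If $v=\infty$ and no $k_j$ is a power of $p$, this remains true after adding to the list the field generated by all periods of $t$-motives over $\bar K$.
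\end{thm}

For example, $\pitilde$ and the numbers $\sum_{n\geq 0}\theta^{-k^n}$, where $k\neq p$ runs through the integers $\geq 2$ which are not perfect powers, are algebraically independent over $\bar K$.

\medskip

Both theorems are proved by Mahler's method in several variables. In Section~\ref{sec:prolongations}, we use prolongations to deal with points at which a Mahler system is singular. In Section~\ref{sec:specialization}, we show that transcendence degrees are preserved along sequences of points which we call \emph{admissible}. This step follows the strategy of Adamczewski and Faverjon \cite{AF}, \cite{AF23}, which goes back to Loxton and van der Poorten \cite{LvdP82}. We owe to them the ideas of iterating the different systems at matching speeds, and of building the auxiliary function on the Zariski closure of the resulting algebraic data. We only need transcendence degrees, and this allows a short self-contained argument.

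The work specific to characteristic $p$ is the proof that suitable Mahler orbits are admissible in spite of \eqref{eq:counterexample}. It occupies Sections~\ref{sec:powers} and~\ref{sec:orbits}. Writing $k=p^el$ with $l$ prime to $p$, we split the $k^a$-th power map into a power of Frobenius and the $l^a$-th power map. The Frobenius parts of independent bases grow at different rates, and the valuation separates them. The remaining parts converge to $p$-adic powers, and hyperderivatives separate those. The two theorems are then deduced in Sections~\ref{sec:functions} and~\ref{sec:values}.

\section{Generalities}

\subsection{Base fields and heights}

Throughout, $L$ is a function field in one variable over some field, $v:L^\times\to\ZZ$ is the normalized valuation at a place of $L$, and $L_v$ is the completion. The height of a tuple or matrix $\xi=(\xi_i)$ over $L$ is
\[ h(\xi)=\sum_{v'}\deg(v')\cdot\max\bigl(0,\max_i(-v'(\xi_i))\bigr), \]
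where $v'$ runs through the places of $L$. The height is subadditive for concatenation of tuples and for products of matrices. For a fixed polynomial $P$ over $L$, one has $h(P(\xi))\leq\deg(P)h(\xi)+O(1)$. The product formula gives $h(c)=h(1/c)$, and hence Liouville's inequality
\begin{equation}\label{eq:liouville}
 |v(c)|\leq h(c)\quad\text{for all }c\in L^\times .
\end{equation}

\subsection{Power series and operators}

For $X=(X_1,\ldots,X_s)$, let $L\{X\}$ be the ring of those series $u=\sum_\mu c_\mu X^\mu\in L\ps{X}$ for which there is a constant $c\geq0$ with
\begin{equation}\label{eq:convergent}
 v(c_\mu)\geq -c\,(|\mu|+1)\quad\text{for all }\mu .
\end{equation}
These are the series with coefficients in $L$ which converge $v$-adically near the origin. If $u$ vanishes to order at least $T$ at the origin, and $v(x_i)\geq M>c$ for all $i$, then
\begin{equation}\label{eq:small}
 v(u(x))\geq TM-c\,(T+1).
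\end{equation}

The hyperderivatives of a Laurent series $f$ in one variable $x$ are defined by $f(x+\varepsilon)=\sum_{i\geq0}(\hde{i}f)(x)\varepsilon^i$. They preserve $L\{x\}$. In characteristic $p$, the operator $\hde{i}$ is linear over the $Q$-th powers whenever $Q>i$ is a power of $p$.

\subsection{Mahler systems}\label{subsec:systems}

Let $f\neq0$ be a $k$-Mahler function in the variable $x$. Multiplying $f$ by a power of $x$ gives another $k$-Mahler function, so we may always assume that $f$ is a power series. An equation \eqref{eq:mahler} of minimal order has $p_0p_r\neq0$. Indeed, if $p_0=0$, sorting the terms by their exponent modulo $k$ gives an equation of smaller order. Hence, $f$ is the first entry of a column vector $\vf$ of power series satisfying a \emph{Mahler system}
\begin{equation}\label{eq:system}
 \vf(x)=B(x)\,\vf(x^k)
\end{equation}
with an invertible matrix $B$ of rational functions.

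Now assume that $f$ has coefficients in $\bar K\subseteq\CC_v$. Since $p_0\neq0$, Equation~\eqref{eq:mahler} expresses every coefficient of $f$ of large index as a linear combination of earlier ones, with multipliers from a finite set. Therefore, $f\in L\{x\}$ for some finite extension $L$ of $K$. Iterating \eqref{eq:system} continues $f$ meromorphically to the open unit disc. If $\alpha\in\bar K^\times$ lies in this disc and is not a pole of $f$, we call $f(\alpha)$ a \emph{$k$-Mahler value}.

\subsection{Convention on linear disjointness}\label{subsec:disjoint}

Extensions $E_1,\ldots,E_m$ of a field $E_0$ inside a common field are called \emph{linearly disjoint} if the multiplication map on $E_1\otimes_{E_0}\cdots\otimes_{E_0}E_m$ is injective. This can be checked on finitely generated subextensions. Finitely generated extensions are called \emph{free} if
\[ \trdeg_{E_0}(E_1\cdots E_m)=\sum_{j=1}^m\trdeg_{E_0}E_j . \]
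If they are free and all but at most one of them are regular over $E_0$, then they are linearly disjoint. This follows by induction from \cite[Ch.~VIII, Thm.~4.12]{La}. Every extension of an algebraically closed field is regular.

\section{Prolongations of Mahler systems}\label{sec:prolongations}

Let $L$ have characteristic $p$, and let $\vf\in L\{x\}^r$ satisfy \eqref{eq:system} with $B\in\GL_r(L(x))$. Replacing $x$ by $x+\varepsilon$ and comparing coefficients of $\varepsilon^i$, we obtain
\begin{equation}\label{eq:prolongation}
 (\hde{i}\vf)(x)=\sum_{j=0}^iB_{ij}(x)\,(\hde{j}\vf)(x^k),\qquad B_{ii}=(kx^{k-1})^iB,
\end{equation}
with matrices $B_{ij}$ over $L(x)$. The equations for $0\leq i\leq J$ form a block triangular system, the \emph{$J$-th prolongation} of \eqref{eq:system}. It is the counterpart for Mahler systems of the prolongation of $t$-motives in \cite{Ma}. If $p\nmid k$, its matrix is invertible, so it is again a Mahler system.

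\begin{prop}\label{prop:regular-point}
Let $\xi=f(\alpha)$ be a $k$-Mahler value. Then there are a finite extension $L$ of $K(\alpha)$, a vector $\vf\in L\{x\}^r$ and a vector $\omega\in L_v^r$ such that $\xi\in L(\omega)$, and such that for all large $a$,
\[ \vf(\alpha^{k^a})=A_a\,\omega\qquad\text{with }A_a\in\GL_r(L),\quad h(A_a)=O(k^a). \]
\end{prop}

\begin{proof}
We start with a system \eqref{eq:system} over a field $L\ni\alpha$ such that $f$ is the first entry of $\vf$. Then $f(x)=b_a(x)\vf(x^{k^a})$, where $b_a$ is the first row of $B(x)B(x^k)\cdots B(x^{k^{a-1}})$. The points $\alpha^{k^a}$ are distinct, so almost all factors are regular at $\alpha$. Hence, the order of the pole of $b_a$ at $\alpha$ is bounded by some $J$ independent of $a$. Expanding at $x=\alpha$, we see that for large $a$ the number $\xi$ is an $L$-linear combination of the entries of the vectors $(\hde{j}\vf)(\alpha^{k^a})$ with $j\leq J$.

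If $p\nmid k$, we replace the system by its $J$-th prolongation. If $p\mid k$, then $x^{k^a}-\alpha^{k^a}$ vanishes at $\alpha$ to order at least $p^a$, and only $j=0$ contributes once $p^a>J$. In both cases, we now have a Mahler system such that $\xi\in L(\vf(\alpha^{k^a}))$ for all large $a$.

Choose $a_0$ so large that this holds for $a=a_0$, and that $B$ is defined and invertible at $\alpha^{k^a}$ for all $a\geq a_0$. Put $\omega=\vf(\alpha^{k^{a_0}})$ and
\[ A_a=B(\alpha^{k^{a-1}})^{-1}\cdots B(\alpha^{k^{a_0}})^{-1}. \]
The factor $B(\alpha^{k^i})^{-1}$ has height $O(k^i)$, and so $h(A_a)=O(k^a)$.
\end{proof}

\section{Specialization along admissible sequences}\label{sec:specialization}

In this section, the constant field of $L$ is arbitrary, and $(M_n)$ is a sequence of positive real numbers tending to infinity.

\begin{defn}\label{def:admissible}
A sequence of points $x(n)\in(L^\times)^s$ is \emph{admissible} with respect to $(M_n)$ if
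\begin{enumerate}
\item $h(x(n))=O(M_n)$,
\item there is $\eta>0$ such that $v(x_i(n))\geq\eta M_n$ for all $i$ and all large $n$,
\item\label{item:nonvanishing} for every $0\neq u\in L\{X\}$, one has $u(x(n))\neq0$ for all large $n$, and $v(u(x(n)))=O(M_n)$.
\end{enumerate}
\end{defn}

Admissibility is preserved when we pass to a subsequence or omit some of the coordinates.

\begin{thm}\label{thm:specialization}
Let $x(n)$ be admissible, $\vg\in L\{X\}^r$ and $\omega\in L_v^r$. Assume that for all large $n$,
\[ \vg(x(n))=A(n)\,\omega\qquad\text{with }A(n)\in\GL_r(L),\quad h(A(n))=O(M_n). \]
Then $\trdeg_LL(\omega)=\trdeg_{L(X)}L(X)(\vg)$.
\end{thm}

The auxiliary construction is contained in the following lemma.

\begin{lem}\label{lem:auxiliary}
Let $x(n)$ be admissible, and let $y(n)\in L^e$ with $h(y(n))=O(M_n)$. Assume that some $0\neq H\in L\{X\}[Y_1,\ldots,Y_e]$ vanishes at $(x(n),y(n))$ for all large $n$. Then so does some polynomial $0\neq P\in L[X,Y]$.
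\end{lem}

\begin{proof}
Let $\delta$ be the total degree of $H$ in $Y$. By condition \eqref{item:nonvanishing} of Definition~\ref{def:admissible}, we have $\delta\geq1$, and in particular $e\geq1$. As $L$ is infinite, we can make an $L$-linear change of the variables $Y$ after which the coefficient $u\in L\{X\}$ of $Y_e^\delta$ in $H$ is nonzero. Choose $\kappa>0$ such that $h(x(n),y(n))\leq\kappa M_n$ and $v(u(x(n)))\leq\kappa M_n$ for large $n$. Fix an integer $\lambda>3\kappa/\eta$.

For $P\in L[X,Y]$ of total degree at most $D$, division by $H$ with respect to $Y_e$ gives
\[ u^DP\equiv\tilde P\pmod{H\cdot L\{X\}[Y]}, \]
where $\tilde P\in L\{X\}[Y]$ has degree less than $\delta$ in $Y_e$, and total degree at most $D$ in $Y$. The map $P\mapsto\tilde P$ is $L$-linear.

We ask that every coefficient of $\tilde P$, as a polynomial in $Y$, vanishes to order at least $\lambda D$ at $X=0$. These are at most $\delta(D+1)^{e-1}(\lambda D)^s$ linear conditions over $L$ on the $\binom{D+s+e}{s+e}$ coefficients of $P$. So for $D$ large there is a solution $P\neq0$, and we fix such $D$ and $P$.

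By \eqref{eq:small} and \eqref{eq:liouville}, we have $v(\tilde P(x(n),y(n)))\geq(\lambda\eta-\kappa)DM_n-O(1)$. Since $H$ vanishes at these points, we get
\[ v\bigl(P(x(n),y(n))\bigr)\geq(\lambda\eta-2\kappa)DM_n-O(1). \]
On the other hand, $P(x(n),y(n))$ is an element of $L$ of height at most $\kappa DM_n+O(1)$. As $\lambda\eta-2\kappa>\kappa$, Inequality~\eqref{eq:liouville} forces it to be zero for all large $n$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:specialization}]
Number the entries of $\vg$ so that $g_1,\ldots,g_d$ is a transcendence basis of $L(X)(\vg)$ over $L(X)$. Every entry of $\vg$ is a root of a nonzero polynomial over $L[X,g_1,\ldots,g_d]$. The leading coefficients of these polynomials are nonzero elements of $L\{X\}$, so they do not vanish at $x(n)$ for large $n$. Hence, $L(\omega)=L(\vg(x(n)))$ has transcendence degree at most $d$ over $L$.

Assume that it is less than $d$. Then the monomials in $\omega$ of degree at most $D$ span an $L$-vector space $W$ of dimension $O(D^{d-1})$. We fix $D$ such that $\dim W<N:=\binom{D+d}{d}$. The $N$ monomials of degree at most $D$ in $g_1(x(n)),\ldots,g_d(x(n))$ lie in $W$. Their coordinates in a fixed basis of $W$ are fixed polynomials in the entries of $A(n)$. By Cramer's rule, there is a polynomial $0\neq R_n\in L[Z_1,\ldots,Z_d]$ of degree at most $D$ with
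\begin{equation}\label{eq:Rn}
 R_n\bigl(g_1(x(n)),\ldots,g_d(x(n))\bigr)=0,
\end{equation}
whose coefficient vector $y(n)\in L^N$ has height $O(M_n)$.

Let $\pfrak\subseteq L[X,Y_1,\ldots,Y_N]$ be maximal among the ideals whose zero set contains $(x(n),y(n))$ for infinitely many $n$, and pass to the subsequence of those $n$. By maximality, a polynomial outside $\pfrak$ vanishes at $(x(n),y(n))$ for only finitely many $n$. In particular, $\pfrak$ is prime. By admissibility, $\pfrak\cap L[X]=0$. So after renumbering the $Y_i$, the domain $S=L[X,Y]/\pfrak$ is algebraic over a polynomial subring $S_0=L[X,Y_1,\ldots,Y_e]$. Let $E_0\subseteq E$ be the fraction fields of $S_0\subseteq S$. Then $E=E_0\otimes_{S_0}S$ is finite over $E_0$.

Let $R\in S[Z]$ be the polynomial with coefficients $Y_1,\ldots,Y_N$. It specializes to $R_n$ at $(x(n),y(n))$, so it is nonzero. Its norm from $E[Z]$ to $E_0[Z]$ is nonzero and divisible by $R$ in $E[Z]$. Clearing denominators, we find $0\neq G\in S_0[Z]$ which is divisible by $R$ in $S[Z]$. Put
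\[ H=G\bigl(X,Y_1,\ldots,Y_e,g_1(X),\ldots,g_d(X)\bigr)\in L\{X\}[Y_1,\ldots,Y_e]. \]
Then $H\neq0$, because $g_1,\ldots,g_d$ are algebraically independent over $L(X)$. By \eqref{eq:Rn}, $H$ vanishes at $(x(n),y_1(n),\ldots,y_e(n))$ for all large $n$. Lemma~\ref{lem:auxiliary} now gives a nonzero element of $L[X,Y_1,\ldots,Y_e]$ vanishing at these points for all large $n$. This element lies in $\pfrak$, which contradicts the choice of $S_0$.
\end{proof}

We will verify admissibility by the following criterion. For $w\in\RR_{>0}^s$, the \emph{weight} of a monomial $X^\mu$ is $\sum_iw_i\mu_i$.

\begin{lem}\label{lem:criterion}
Let $x(n)\in(L^\times)^s$ satisfy $h(x(n))=O(M_n)$ and $v(x_i(n))/M_n\to w_i>0$. Assume that
\[ v(P(x(n)))=\sigma M_n+o(M_n) \]
for every polynomial $0\neq P\in L[X]$ all of whose monomials have the same weight $\sigma$. Then $x(n)$ is admissible.
\end{lem}

\begin{proof}
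Let $0\neq u\in L\{X\}$, and let $c$ be as in \eqref{eq:convergent}. There are only finitely many monomials of bounded weight. So $u=P+u'$, where $P$ is as in the statement, and all monomials of $u'$ have weight at least $\sigma'$ for some $\sigma'>\sigma$. Choose $0<\epsilon<1$ with $(1-\epsilon)\sigma'>\sigma$. For large $n$, we have $v(x_i(n))-c\geq(1-\epsilon)w_iM_n$ for all $i$, and therefore
\[ v(u'(x(n)))\geq(1-\epsilon)\sigma'M_n-c>v(P(x(n))). \]
Hence, $v(u(x(n)))=v(P(x(n)))=O(M_n)$.
\end{proof}

\section{Linear independence of $p$-adic powers}\label{sec:powers}

In this section, $L$ is a global function field with constant field $\FF$ of cardinality $p^\nu$, and $v$ is a place of degree one. We fix a uniformizer $\pi\in L$, so that $L_v=\FF\ls{\pi}$. As $\pi$ is a separating element, the hyperderivatives with respect to $\pi$ preserve $L$, and the kernel of $\hde{1}$ on $L$ is $L^p$. By induction, $L\cap L_v^Q=L^Q$ for every power $Q$ of $p$.

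If $\gamma\in L$ is a one-unit, i.e.~$v(\gamma-1)>0$, then $\gamma^y\in L_v$ is defined for $y\in\ZZ_p$, and depends continuously on $y$. Let $\cU\subseteq L_v^\times$ be the group generated by $L^\times$ and all these powers.

The next lemma is of a known type. Powers of a single algebraic series are treated in \cite{AMP}, and the argument for the second part is the one in \cite{Ki}.

\begin{lem}\label{lem:powers}
\begin{enumerate}
\item Elements of $\cU$ which are pairwise distinct modulo $L^\times$ are linearly independent over $L$.
\item Let $1,y_1,\ldots,y_m\in\ZZ_p$ be linearly independent over $\QQ$, and let $\gamma_1,\ldots,\gamma_m\in L$ be one-units. If $\gamma_1^{y_1}\cdots\gamma_m^{y_m}\in L$, then $\gamma_1=\ldots=\gamma_m=1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Every $\xi\in\cU$ lies in $L^\times\cdot L_v^Q$ for every power $Q$ of $p$. Hence, $\hde{i}\xi\in L\xi$ for all $i$. Suppose that there is a linear relation, and take one with the least number of terms. After absorbing the coefficients and dividing by the first term, it reads
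\[ 1+\xi_2+\ldots+\xi_N=0, \]
where $N\geq2$, and $1,\xi_2,\ldots,\xi_N\in\cU$ are distinct modulo $L^\times$. Applying $\hde{i}$ with $i\geq1$ gives a shorter relation, which has to be trivial. So $\hde{i}\xi_2=0$ for all $i\geq1$. This means $\xi_2\in\FF^\times\subseteq L^\times$, a contradiction.

(2) Let $b\in L$ be the product, and let $Q$ be a power of $p$. Choose integers $n_j\equiv y_j\pmod Q$. Then $b\prod_j\gamma_j^{-n_j}\in L\cap L_v^Q=L^Q$, so its divisor is divisible by $Q$. Letting $Q$ grow, we get
\[ \dv(b)=\sum_{j=1}^my_j\dv(\gamma_j) \]
as divisors with coefficients in $\ZZ_p$. By the assumption on the $y_j$, all $\dv(\gamma_j)$ vanish. So the $\gamma_j$ are constant one-units, and hence equal to $1$.
\end{proof}

\section{Admissibility of Mahler orbits}\label{sec:orbits}

Let $k_1,\ldots,k_m\geq2$ be pairwise multiplicatively independent, let $p$ be a prime, and write $k_j=p^{e_j}l_j$ with $p\nmid l_j$. We first decide how often to iterate each of the maps $x\mapsto x^{k_j}$. We need to control real and $p$-adic limits at the same time, without assuming that the numbers $1/\log k_j$ are linearly independent over $\QQ$.

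\begin{lem}\label{lem:exponents}
Let $\nu\geq1$. There are sequences $M_n\to\infty$ and $a(n)\in(\nu\NN)^m$ with the following properties.
\begin{enumerate}
\item The limits $\rho_j=\lim_nk_j^{a_j(n)}/M_n$ exist, and they are positive and linearly independent over $\QQ$.
\item The sequence $a(n)$ is eventually constant modulo every positive integer. In particular, the limits $y_j=\lim_nl_j^{a_j(n)}$ exist in $\ZZ_p$.
\item The number $1$ and the $y_j$ with $l_j>1$ are linearly independent over $\QQ$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V\subseteq\RR^m$ be the smallest subspace defined over $\QQ$ which contains $u=(1/\log k_1,\ldots,1/\log k_m)$. Then $\Lambda=V\cap(\nu\ZZ)^m$ is a lattice in $V$. For $i\neq j$, the ratio $u_i/u_j$ is irrational, so the projection of $V$ to the coordinates $i$ and $j$ is all of $\RR^2$.

It follows that the characters $\xi\mapsto k_j^{\xi_j}$ of $V$ are pairwise distinct, and hence linearly independent. Each of their countably many nontrivial rational linear combinations is a nonzero real analytic function, and so vanishes on a set of measure zero. Therefore, we can fix $\xi\in V$ such that the numbers $\rho_j=k_j^{\xi_j}$ are linearly independent over $\QQ$.

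In the same way, the trivial character and the characters $a\mapsto l_j^{a_j}$ with $l_j>1$ are pairwise distinct on every subgroup of finite index in $\Lambda$. So a nontrivial rational linear combination of them does not vanish identically on any coset of such a subgroup. These characters extend to continuous maps from the profinite completion $\hat\Lambda$ to $\ZZ_p^\times$, and the zero set of each such combination is then closed and nowhere dense in $\hat\Lambda$. By Baire's theorem, we can fix $\hat a\in\hat\Lambda$ outside all these zero sets.

By Kronecker's theorem, the half-line $\{Tu\mid T\geq T_0\}$ is dense in $V/n!\Lambda$ for all $T_0$ and $n$. Hence, there are $T_n\to\infty$ and $a(n)\in\Lambda$ with positive coordinates such that
\[ a(n)\equiv\hat a\pmod{n!\hat\Lambda}\qquad\text{and}\qquad a(n)-T_nu\to\xi . \]
With $M_n=\exp(T_n)$, all three properties hold.
\end{proof}

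We can now prove the non-vanishing theorem. The example \eqref{eq:counterexample} shows that its condition on powers of $p$ cannot be dropped.

\begin{thm}\label{thm:admissible}
Let $L$, $v$ and $\nu$ be as in Section~\ref{sec:powers}, and let $M_n$ and $a(n)$ be as in Lemma~\ref{lem:exponents}. For each $j$, let $\beta_j=(\beta_{j1},\ldots,\beta_{js_j})$ be a tuple of multiplicatively independent elements of $L^\times$ of positive valuation. Assume that $s_j=1$ if $k_j$ is a power of $p$. Then the sequence
\[ x(n)=\Bigl(\beta_{ji}^{\,k_j^{a_j(n)}}\Bigr)_{1\leq j\leq m,\ 1\leq i\leq s_j} \]
is admissible.
\end{thm}

No condition is imposed on the relations between different tuples $\beta_j$.

\begin{proof}
We check the assumptions of Lemma~\ref{lem:criterion}. Clearly, $h(x(n))=O(M_n)$, and the weights are $w_{ji}=\rho_jv(\beta_{ji})$. Let $\Gamma_j$ be the group of elements of valuation zero in the free abelian group generated by $\beta_j$. If $k_j$ is a power of $p$, then $\Gamma_j$ is trivial.

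Let $P\neq0$ be a polynomial all of whose monomials have the same weight, and let $X^\mu$ be one of these monomials. As the $\rho_j$ are linearly independent over $\QQ$, every monomial of $X^{-\mu}P$ has weight zero in each block of variables separately. So we can view $X^{-\mu}P$ as a nonzero element $P^*$ of the group algebra $L[\Gamma_1\times\ldots\times\Gamma_m]$. Its value at $x(n)$ is its image under the $L$-linear map
\[ \mathrm{ev}_n:(\gamma_1,\ldots,\gamma_m)\mapsto\prod_{j=1}^m\gamma_j^{\,k_j^{a_j(n)}}. \]
We have to show that $v(\mathrm{ev}_n(P^*))=o(M_n)$.

\smallskip

We first separate the Frobenius parts. Number the bases so that $1,\ldots,t$ are the indices $j$ with $e_j>0$ and $l_j>1$. For these indices, the numbers $\tau_j=e_j\log p/\log k_j$ lie in $(0,1)$. They are distinct, because $\tau_i=\tau_j$ means $k_i^{e_j}=k_j^{e_i}$. So we may assume $\tau_1<\ldots<\tau_t$. Put $Q_0(n)=1$, and
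\[ Q_j(n)=p^{e_ja_j(n)}\sim(\rho_jM_n)^{\tau_j}\qquad(1\leq j\leq t). \]
Each $Q_j(n)$ is a power of $\#\FF$, since $\nu$ divides $a_j(n)$. Furthermore,
\begin{equation}\label{eq:scales}
 Q_j(n)/Q_{j-1}(n)\to\infty\quad(1\leq j\leq t),\qquad Q_t(n)=o(M_n).
\end{equation}
The group algebra is the tensor product over $\FF$ of
\[ R_0=L\Bigl[\prod_{p\nmid k_j}\Gamma_j\Bigr]\qquad\text{and}\qquad R_j=\FF[\Gamma_j]\quad(1\leq j\leq t). \]
Let $\epsilon_{0,n}:R_0\to L_v$ be the restriction of $\mathrm{ev}_n$. For $1\leq j\leq t$, let $\epsilon_{j,n}:R_j\to L_v$ be the $\FF$-linear map sending $\gamma\in\Gamma_j$ to its $l_j^{a_j(n)}$-th power. As raising to the power $Q_j(n)$ is $\FF$-linear, we have
\begin{equation}\label{eq:tensor}
 \mathrm{ev}_n(r_0\otimes\cdots\otimes r_t)=\prod_{j=0}^t\epsilon_{j,n}(r_j)^{Q_j(n)} .
\end{equation}

\smallskip

Next, we pass to the limit in each factor. Write $\gamma\in\Gamma_j$ as $\zeta\gamma'$ with $\zeta\in\FF^\times$ and a one-unit $\gamma'\in L$. As $\Gamma_j$ is torsion free, $\gamma'=1$ only for $\gamma=1$. The sequence $a\mapsto\zeta^{l_j^a}$ is eventually periodic, so it is eventually constant along $a_j(n)$. Hence, the $l_j^{a_j(n)}$-th powers of $\gamma$ converge to $(\gamma')^{y_j}$ times an element of $\FF^\times$.

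Therefore, for $0\leq j\leq t$ the maps $\epsilon_{j,n}$ converge pointwise to a homomorphism $\epsilon_j:R_j\to L_v$, and $\epsilon_0$ is $L$-linear. By Lemma~\ref{lem:exponents}(3) and Lemma~\ref{lem:powers}(2), $\epsilon_j$ sends distinct group elements to elements of $\cU$ which are distinct modulo $L^\times$. By Lemma~\ref{lem:powers}(1), every $\epsilon_j$ is injective.

\smallskip

Finally, choose finite dimensional $\FF$-subspaces $W_j\subseteq R_j$ with $P^*\in W_0\otimes\cdots\otimes W_t$. Since $\epsilon_j$ embeds $W_j$ into $\FF\ls{\pi}$, there is a basis $(r_{ji})_i$ of $W_j$ for which the integers $d_{ji}=v(\epsilon_j(r_{ji}))$ are pairwise distinct. For large $n$, we also have $v(\epsilon_{j,n}(r_{ji}))=d_{ji}$. By \eqref{eq:tensor},
\[ v\bigl(\mathrm{ev}_n(r_{0i_0}\otimes\cdots\otimes r_{ti_t})\bigr)=\sum_{j=0}^tQ_j(n)\,d_{ji_j}. \]
By \eqref{eq:scales}, for large $n$ these integers are distinct for distinct tuples $(i_0,\ldots,i_t)$. As $P^*$ is a nontrivial $\FF$-linear combination of these tensors, $v(\mathrm{ev}_n(P^*))$ is equal to one of them. Hence, it is $O(Q_t(n))=o(M_n)$.
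\end{proof}

\section{Algebraic independence of Mahler functions}\label{sec:functions}

In this section, $F$ is an arbitrary field of characteristic $p\geq0$.

\begin{thm}\label{thm:functions}
Let $k_1,\ldots,k_m\geq2$ be pairwise multiplicatively independent. Then the subfields $\cM_{k_1},\ldots,\cM_{k_m}$ of $F\ls{z}$ are linearly disjoint over $F(z)$.
\end{thm}

We need two lemmas. The first one is the form in which Theorem~\ref{thm:specialization} is used here and in the next section.

\begin{lem}\label{lem:free}
Let $x(n)=(x_1(n),\ldots,x_m(n))$ be an admissible sequence over $L$, divided into blocks of coordinates, and let $X_1,\ldots,X_m$ be the corresponding blocks of variables. For each $j$, let $\vg_j$ be a vector over $L\{X_j\}$ and $\omega_j$ a vector over $L_v$. Assume that $\vg_j(x_j(n))=A_j(n)\omega_j$ for large $n$, with invertible matrices $A_j(n)$ over $L$ of height $O(M_n)$. Then $L(\omega_1),\ldots,L(\omega_m)$ are free over $L$.
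\end{lem}

\begin{proof}
The map $L\ps{X_1}\otimes_L\cdots\otimes_LL\ps{X_m}\to L\ps{X}$ is injective. So the fields $L(X_j)(\vg_j)$ are free over $L$, and hence
\[ \trdeg_{L(X)}L(X)(\vg_1,\ldots,\vg_m)=\sum_{j=1}^m\trdeg_{L(X_j)}L(X_j)(\vg_j). \]
Now apply Theorem~\ref{thm:specialization} to the left hand side, and to each term on the right hand side.
\end{proof}

The second lemma provides regularity. For $p\nmid k$, see \cite[Thm.~1.4 and Cor.~1.3]{Fe2}.

\begin{lem}\label{lem:regular}
Let $k\geq2$ not be a power of $p$, and let $\varphi$ be the substitution $z\mapsto z^k$. Let $E\subseteq F\ls{z}$ be a finitely generated extension of $F(z)$ with $\varphi(E)\subseteq E$. Then $E$ is regular over $F(z)$.
\end{lem}

\begin{proof}
As $F\ls{z}$ is separable over $F(z)$, we only need that $F(z)$ is algebraically closed in $E$. Since $F\ls{z}\cap\bar F(z)=F(z)$, we may assume that $F$ is algebraically closed.

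Let $N$ be the algebraic closure of $F(z)$ in $E$. It is finite over $F(z)$, and it contains $N'=\varphi(N)$. From $[N':F(z^k)]=[N:F(z)]$ we get $[N:N']=k$. As $z$ has degree $k$ over $F\ls{z^k}\supseteq N'$, it follows that $N=N'(z)$.

Put $\chi=2-2g-s$, where $g$ is the genus of $N$, and $s\geq2$ is the number of places of $N$ at which $z$ has a zero or a pole. By means of $\varphi$, the pair $(N',z^k)$ has the same invariants. Write $k=Ql$, where $Q$ is a power of $p$ and $l>1$ is prime to $p$ (with $Q=1$ if $p=0$). The extension $N'(z^Q)/N'$ is a tame Kummer extension of degree $l$, unramified outside the zeros and poles of $z^k$. The extension $N/N'(z^Q)$ is purely inseparable, so it changes neither the genus nor the number of these places. Hence, the Riemann--Hurwitz formula gives $\chi=l\chi$.

So $\chi=0$, and therefore $s=2$. The only zero of $z$ is then the place given by the embedding $N\subseteq F\ls{z}$, and this zero is simple. Hence, $[N:F(z)]=1$.
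\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:functions}]
Let $L=F(z)$, and let $v$ be the order at $z=0$. Take finitely many $k_j$-Mahler functions for each $j$. By Section~\ref{subsec:systems}, and by forming direct sums of systems, they lie in a field $E_j=L(\vf_j(z))$, where $\vf_j$ is a vector over $F\ps{x}$ with
\[ \vf_j(x)=B_j(x)\vf_j(x^{k_j}) \]
for an invertible matrix $B_j$ over $F(x)$. It suffices to show that $E_1,\ldots,E_m$ are linearly disjoint over $L$.

Choose $M_n$ and $a(n)$ with property (1) of Lemma~\ref{lem:exponents}, and put $x_j(n)=z^{k_j^{a_j(n)}}$. The weights $\rho_j$ are linearly independent over $\QQ$, so distinct monomials have distinct weights. By Lemma~\ref{lem:criterion}, the sequence $x(n)$ is admissible. Furthermore,
\[ \vf_j(z^{k_j^a})=B_j(z^{k_j^{a-1}})^{-1}\cdots B_j(z)^{-1}\,\vf_j(z), \]
and the matrix on the right hand side has height $O(k_j^a)$. By Lemma~\ref{lem:free} with $\vg_j=\vf_j$ and $\omega_j=\vf_j(z)$, the fields $E_j$ are free over $L$.

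The field $E_j$ is stable under $z\mapsto z^{k_j}$, and at most one $k_j$ is a power of $p$. So by Lemma~\ref{lem:regular}, all but at most one of the $E_j$ are regular over $L$. By Section~\ref{subsec:disjoint}, they are linearly disjoint.
\end{proof}

\begin{cor}\label{cor:functions}
Let $k_1,\ldots,k_m\geq2$ be pairwise multiplicatively independent, and let $f_j\in F\ls{z}$ be a $k_j$-Mahler function. Then $f_1,\ldots,f_m$ are algebraically dependent over $F(z)$ if and only if there is an index $j$ such that $f_j$ is rational, or such that $k_j$ is a power of $p$ and $f_j$ is algebraic.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:functions}, the $f_j$ are algebraically dependent if and only if one of them is algebraic. If $k_j$ is not a power of $p$, then an algebraic $f_j$ is rational by Lemma~\ref{lem:regular}.
\end{proof}

\section{Algebraic independence of Mahler values and periods}\label{sec:values}

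We return to $K=\FF_q(\theta)$ with a place $v$, and to the fields $\cV_k\subseteq\CC_v$ generated by the $k$-Mahler values.

\begin{thm}\label{thm:values}
Let $k_1,\ldots,k_m\geq2$ be pairwise multiplicatively independent. Then $\cV_{k_1},\ldots,\cV_{k_m}$ are linearly disjoint over $\bar K$. In particular, if $\xi_j$ is a transcendental $k_j$-Mahler value, then $\xi_1,\ldots,\xi_m$ are algebraically independent over $\bar K$.
\end{thm}

\begin{rem}
In characteristic zero, transcendental Mahler values at multiplicatively independent points are algebraically independent, whatever the bases are (see \cite{AF}). This fails here. For $v=\infty$ and $b\in\{\theta,\theta+1\}$, the value of the $q$-Mahler function $\prod_{i\geq1}(1-bx^{q^i})$ at $x=1/b$ is a nonzero algebraic multiple of $1/\pitilde$. Indeed, $\theta$ and $\theta+1$ define the same Carlitz module.
\end{rem}

To pass from arbitrary points to multiplicatively independent ones, we use a device of Loxton and van der Poorten \cite{LvdP78}.

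\begin{lem}\label{lem:monomials}
Let $\alpha_1,\ldots,\alpha_N\in\bar K^\times$ have positive valuation. Then there is a tuple $\beta$ of multiplicatively independent elements of $\bar K^\times$ of positive valuation such that $\alpha_i=\zeta_i\beta^{\mu_i}$ for all $i$, with roots of unity $\zeta_i$ and nonzero vectors $\mu_i$ of nonnegative integers.
\end{lem}

\begin{proof}
The group $\bar K^\times$ modulo torsion is a $\QQ$-vector space on which $v$ is a linear form. Let $W$ be the span of the $\alpha_i$. The rays through the $\alpha_i$ meet the affine hyperplane $\{v=1\}$ of $W$ in finitely many points. Choose a simplex in this hyperplane which contains these points and whose vertices form a basis of $W$. Each $\alpha_i$ is a nonnegative rational combination of the vertices. Dividing the vertices by a common denominator of the coefficients, and lifting them to $\bar K^\times$, we obtain $\beta$.
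\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm:values}]
Take finitely many $k_j$-Mahler values for each $j$, and apply Proposition~\ref{prop:regular-point} to each of them. This gives a finite extension $L$ of $K$, and for each $j$ finitely many triples $(\alpha,\vf,\omega)$. Let $\omega_j$ be the concatenation of the vectors $\omega$ belonging to the base $k_j$. The chosen $k_j$-Mahler values lie in $L(\omega_j)$. By Section~\ref{subsec:disjoint}, it suffices to show that the fields $\bar K(\omega_j)$ are free over $\bar K$. This is equivalent to the $L(\omega_j)$ being free over $L$, and we may enlarge $L$ by a finite extension.

If $k_j$ is not a power of $p$, choose $\beta_j$ by applying Lemma~\ref{lem:monomials} to the points $\alpha$ belonging to $k_j$. Enlarge $L$ so that it contains these tuples, and then enlarge its constant field $\FF$ so that $v$ has degree one. If $k_j$ is a power of $p$, let $\beta_j$ consist of a uniformizer $\pi\in L$. Let $a(n)$ and $x(n)=(x_1(n),\ldots,x_m(n))$ be as in Theorem~\ref{thm:admissible}. By that theorem, $x(n)$ is admissible.

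For each triple $(\alpha,\vf,\omega)$ belonging to $k_j$, we claim that there is a series $\hat\alpha\in\FF\ps{X_j}$ without constant term such that
\[ \alpha^{k_j^{a_j(n)}}=\hat\alpha(x_j(n))\quad\text{for all large }n. \]
If $k_j$ is not a power of $p$, write $\alpha=\zeta\beta_j^\mu$. The $k_j^{a_j(n)}$-th power of $\zeta$ is a constant $\zeta'\in\FF^\times$ for large $n$, and we take $\hat\alpha=\zeta'X_j^\mu$. If $k_j$ is a power of $p$, we take the series with $\alpha=\hat\alpha(\pi)$. This works because $k_j^{a_j(n)}$ is then a power of $\#\FF$.

The vector $\vf(\hat\alpha(X_j))$ has entries in $L\{X_j\}$. Its value at $x_j(n)$ is $A_{a_j(n)}\,\omega$, with the matrix from Proposition~\ref{prop:regular-point}, and this matrix has height $O(k_j^{a_j(n)})=O(M_n)$. Let $\vg_j$ be the concatenation of these vectors. Then Lemma~\ref{lem:free} applies, and shows that the fields $L(\omega_j)$ are free over $L$.
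\end{proof}

We finish with the application to periods. Let $v=\infty$, and let $\mathbb T\subseteq\CC_\infty\ps{t}$ be the Tate algebra. For $g=\sum_ic_it^i$, write $g^{(n)}=\sum_ic_i^{q^n}t^i$. A rigid analytically trivial dual $t$-motive over $\bar K$ gives matrices $\Phi\in\Mat_{r\times r}(\bar K[t])$ and $\Psi\in\GL_r(\mathbb T)$ with
\[ \det\Phi\in\bar K^\times\cdot(t-\theta)^s\ \text{ for some }s\geq 0,\qquad\Psi^{(-1)}=\Phi\Psi \]
(see \cite{Pa}). By \cite[Prop.~3.1.3]{ABP}, the entries of $\Psi$ are entire functions whose coefficients lie in a finite extension of $K_\infty$. The periods of the motive are the entries of $\Psi(\theta)^{-1}$. Let $\cP$ be the field generated over $\bar K$ by the periods of all such motives.

\begin{cor}\label{cor:periods}
Let $k_1,\ldots,k_m\geq2$ be pairwise multiplicatively independent, and assume that none of them is a power of $p$. Then $\cP,\cV_{k_1},\ldots,\cV_{k_m}$ are linearly disjoint over $\bar K$.
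\end{cor}

\begin{proof}
By Theorem~\ref{thm:values} for the bases $p,k_1,\ldots,k_m$, it suffices to show that the entries of each $\Psi(\theta)$ are $p$-Mahler values. We do this by the deformation argument of Denis \cite{De}.

Choose a finite extension $L$ of $K$ such that $\Phi$ has entries in $L[t]$, the coefficients of $\Psi$ lie in $L_v$, and $v$ has degree one over the constant field $\FF=\FF_{q^d}$ of $L$. Let $\pi\in L$ be a uniformizer. As $\Psi$ is entire, we can write
\[ \Psi=\sum_{i\geq i_0}\psi_i(t)\pi^i \]
with matrices $\psi_i$ over $\FF[t]$ of degree $o(i)$. Consider the injective $\FF$-algebra homomorphism $\iota:\FF[t]\ls{\pi}\to L\ls{x}$ given by $t\mapsto\theta$ and $\pi\mapsto x$. It turns the $d$-fold twist into the substitution $x\mapsto x^{q^d}$. The matrix $G=\iota(\Psi)$ converges for $0<|x|_\infty<1$, and satisfies
\[ G(\pi)=\Psi(\theta),\qquad G(x)=\iota\bigl(\Phi^{(1)}\cdots\Phi^{(d)}\bigr)\,G(x^{q^d}). \]
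The matrix $\iota(\Phi^{(1)}\cdots\Phi^{(d)})$ is invertible over the compositum $N$ of $L(x)$ and $\iota(L)$. This field is finite over $L(x)$, and stable under $x\mapsto x^{q^d}$. So the $N$-span of the entries of $G$ is finite dimensional over $L(x)$, and stable under this substitution. Hence, the entries of $G$ are $q^d$-Mahler functions, and in particular $p$-Mahler functions.
\end{proof}

\begin{cor}
The following elements of $\CC_\infty$, taken together, are algebraically independent over $\bar K$:
\begin{enumerate}
\item the Carlitz period $\pitilde$,
\item the Carlitz zeta values $\zeta_C(s)$, for $s\geq1$ divisible neither by $p$ nor by $q-1$,
\item the numbers $\sum_{n\geq0}\theta^{-k^n}$, for $k\geq2$ not a perfect power and $k\neq p$.
\end{enumerate}
\end{cor}

\begin{proof}
By Chang and Yu \cite{CY}, the elements in (1) and (2) lie in $\cP$ and are algebraically independent. The bases in (3) are pairwise multiplicatively independent, and none is a power of $p$. The series $\sum_nz^{k^n}$ has unbounded gaps, so it is not rational. By Lemma~\ref{lem:regular}, it is transcendental over $\FF_q(z)$. Putting $z=1/\theta$, we see that the numbers in (3) are transcendental $k$-Mahler values. The claim now follows from Corollary~\ref{cor:periods}.
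\end{proof}

\end{document}
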